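\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Positive curvature on a manifold looking like $\mathbb{CP}^3\times S^7$]{Positive sectional curvature on manifolds looking like $\mathbb{CP}^3\times S^7$, $S^4\times S^7$ and $\mathbb{CP}^2\times S^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct metrics of positive sectional curvature on three simply connected closed manifolds whose cohomology rings are those of $\mb{CP}^3\times S^7$, $S^4\times S^7$ and $\mb{CP}^2\times S^5$. They are the quotients of $S^7\times S^7$ and $S^5\times S^5$ by the diagonal Hopf actions. The first two are the manifolds $M^{13}$ and $N^{11}$ on which Kerin found metrics of almost positive curvature.
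\end{abstract}

\maketitle

\section{Introduction}

Which closed manifolds carry a metric with $\sec>0$ is one of the oldest questions in global Riemannian geometry. For a long time, the only simply connected examples besides the rank one symmetric spaces were those of Berger, Wallach, Aloff--Wallach, Eschenburg and Bazaikin (see \cite{Zi}), and one further $7$-manifold \cite{De,GVZ}. They occur in dimensions $6$, $7$, $12$, $13$ and $24$. Recently Brendle and Hung \cite{BH} added $S^2\times S^2$, and Guo, Fang and Lu \cite{GFL1,GFL2} added $S^2\times S^3$ and $S^3\times S^3$. Many exotic spheres have also been added \cite{HLY,GG,CDN}.

Manifolds with the cohomology ring of $\mb{CP}^3\times S^7$ are natural candidates. Among them are the free linear circle quotients of $S^7\times S^7$, whose topology was studied by Wang and Ziller \cite{WZ}, Shen \cite{Sh}, and Shen and Su \cite{SS}. Shen asks which manifolds admit $\sec\ge0$ or $\sec>0$, and gives criteria for $\sec\ge0$ in this class. Infinitely many of the quotients have $\mathrm{Ric}_2>0$ \cite{DDGR}. Kerin \cite{Ke} showed that one of them, $M^{13}$, has a metric with $\sec>0$ on an open dense set, and so does an $S^3$-quotient $N^{11}$. Such a metric does not give $\sec>0$ by any general principle, as Wilking's non-simply connected examples show \cite{Wi}.

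Throughout this paper, $\mb F$ is $\mb C$ or $\mb H$, and $G$ is the group of unit scalars, acting from the right on $\mb F^m=\mb R^{n+1}$. We assume $m\ge2$, and $m=2$ if $\mb F=\mb H$. We let $G$ act diagonally on $S^n\times S^n$ and put
$$E=S^n\times S^n,\qquad M=E/G,\qquad B=S^n/G.$$
The first projection makes $M$ an $S^n$-bundle over $B$ with a section. Since $n>\dim B$, the rings $H^\ast(M;\mb Z)$ and $H^\ast(B\times S^n;\mb Z)$ are isomorphic.

Our main result is the following.

\begin{theorem}\label{main}
Each of the following simply connected closed manifolds admits a Riemannian metric of positive sectional curvature.
\begin{enumerate}
\item $M^{13}=(S^7\times S^7)/S^1$, with the cohomology ring of $\mb{CP}^3\times S^7$.
\item $N^{11}=(S^7\times S^7)/S^3$, with the cohomology ring of $S^4\times S^7$.
\item $M^{9}=(S^5\times S^5)/S^1$, with the cohomology ring of $\mb{CP}^2\times S^5$.
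\end{enumerate}
\end{theorem}

The first two are Kerin's manifolds, and $M^{13}$ is the quotient with $p_1=8$ in the notation of \cite{Sh}. None of the three has the rational cohomology of any of the positively curved examples recalled above. For instance, $b_6(M^{13})=1$, while the Bazaikin spaces have $b_6=0$. Unlike the classical examples, all three have $b_2\le b_4=1$ together with a nonzero odd Betti number in degree $5$ or $7$.

The theorem rests on a deformation result which holds for all $m$ as above. To state it, write $\Gr(P)$ for the bundle of tangent $2$-planes of a manifold $P$. For a great circle $\gamma\subset S^n$, we call $\gamma\times\gamma\subset E$ a \emph{diagonal torus}. Let $e_1,e_2$ be its unit tangent fields along the two factors, for a common orientation of $\gamma$. Let $e_1^\flat,e_2^\flat\in T^\ast E$ be their duals in the round product metric. The tangent planes of the diagonal tori form a compact submanifold $Z\subset\Gr(E)$.

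\begin{definition}\label{adm}
A metric $g$ on $E$ is \emph{adapted} if there are constants $a,b$ such that, along every diagonal torus,
$$g(e_1,\cdot)=ae_1^\flat+be_2^\flat,\qquad g(e_2,\cdot)=be_1^\flat+ae_2^\flat .$$
It is \emph{admissible} if in addition $\sec_g\ge c\,\dist(\cdot,Z)^2$ near $Z$, for some $c>0$.
\end{definition}

\begin{theorem}\label{deform}
Let $g$ be a $G$-invariant admissible metric on $E$. Suppose that the quotient metric on $M$ has positive curvature on every plane whose horizontal lifts are not in $Z$. Then the quotient metric is a $C^\infty$-limit of metrics of positive sectional curvature.
\end{theorem}

We start from a Cheeger deformation \cite{Ch} of the product metric. Its flat planes are tangent either to diagonal tori or to products of orthogonal great circles. We remove the second family with a calibrating $4$-form and a second Cheeger deformation. For Theorem \ref{deform} we use a projective deformation of the first factor. To first order, it keeps the diagonal tori totally geodesic but tilts most of them out of the horizontal distribution, and this produces positive curvature in $M$. Finally we replace great circles by the geodesics of a generic nearby metric, which allows us to spread this curvature over all the flats.

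The scheme of perturbing a Cheeger deformation along a nondegenerate family of flat tori is due to Brendle and Hung \cite{BH}, and was also used in \cite{GFL1}. Lemma \ref{secondorder} is a form of their minimization lemmas. The idea of changing the background metric to treat the tori on which the second variation vanishes appears in \cite{SV} for $S^2\times S^2$. Conformal changes near the diagonals were used by Bettiol \cite{Be}.

Our metrics on $E$ are not invariant under the other free linear circle actions. We do not settle whether infinitely many manifolds looking like $\mb{CP}^3\times S^7$ admit $\sec>0$.

Section \ref{prelim} collects three general lemmas. In Section \ref{diag} we describe the background metric, and in Section \ref{orth} we remove the orthogonal tori. Section \ref{flow} constructs the geodesic flow that we need. The two theorems are proved in Section \ref{proofs}.

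\section{Preliminary}\label{prelim}

Let $\mc Z$ be a compact submanifold of a manifold $\mc G$. A smooth function on $\mc G$ is \emph{nondegenerate along} $\mc Z$ if it vanishes on $\mc Z$ together with its differential, and its Hessian is positive definite normal to $\mc Z$. Equivalently, it vanishes on $\mc Z$ and is at least $c\,\dist(\cdot,\mc Z)^2$ nearby.

Let $k_s$ be a smooth family of functions on $\mc G$. Dots denote derivatives at $s=0$. Suppose that $k_0$ is nondegenerate along $\mc Z$ and that $\dot k=0$ on $\mc Z$. For $z\in\mc Z$ we define the \emph{second variation}
\begin{equation}\label{Qdef}
Q(z)=\min_{\zeta\in T_z\mc G}\Big(\tfrac12\mathrm{Hess}\,k_0(\zeta,\zeta)+d\dot k(\zeta)+\tfrac12\ddot k(z)\Big).
\end{equation}
The expression in brackets is the coefficient of $s^2$ in $k_s(\sigma_s)$, for any curve $\sigma_s$ with $\sigma_0=z$ and $\dot\sigma=\zeta$.

\begin{lemma}\label{secondorder}
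The function $Q$ is continuous, and depends continuously on the family $k$ in the $C^2$-topology. If $Q>0$ on a compact set $C\subset\mc Z$, then $C$ has a neighbourhood in $\mc G$ on which $k_s>0$ for all sufficiently small $s\neq0$.
\end{lemma}

\begin{proof}
In \eqref{Qdef} it suffices to take $\zeta$ normal to $\mc Z$, where the Hessian is positive definite. This gives the continuity. The function $(\sigma,s)\mapsto k_s(\sigma)$ and its differential vanish on $\mc Z\times\{0\}$. Its normal Hessian at $(z,0)$ is positive definite exactly when $Q(z)>0$. Taylor's formula in a tubular neighbourhood finishes the proof.
\end{proof}

Next let $F$ be a flat totally geodesic surface in a Riemannian manifold $(P,g)$. Take coordinates $(t,r)$ on $F$ in which $g|_F$ has constant coefficients, with determinant $\Delta$. For a symmetric $2$-tensor $h$, put
\begin{equation}\label{Ldef}
L(h)=\Delta^{-1}\big(\partial_t\partial_rh_{tr}-\tfrac12\partial_t^2h_{rr}-\tfrac12\partial_r^2h_{tt}\big).
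\end{equation}

\begin{lemma}\label{firstorder}
The derivative of $\sec_{g+sh}(TF)$ at $s=0$ is $L(h)$.
\end{lemma}

\begin{proof}
The second fundamental form of $F$ is $O(s)$. By the Gauss equation, the derivative equals the first variation of the Gauss curvature of $F$, which is \eqref{Ldef}.
\end{proof}

For covectors $\zeta,\zeta'$, let $R_g(\zeta,\zeta')$ be the unnormalized sectional curvature of their $g$-dual vectors. Let $g^\ast$ denote the dual metric. Suppose that a compact group $K$ with a bi-invariant metric acts by isometries on $(P,g)$. Define $\mu:T^\ast P\to\mf k$ by $\la\mu(\zeta),A\ra=\zeta(A^\ast)$, where $A^\ast$ is the action field of $A$.

\begin{lemma}[\cite{Ch}]\label{cheeger}
For $t>0$, the metric $g'$ with dual metric $g^\ast+t|\mu|^2$ satisfies
$$R_{g'}(\zeta,\zeta')\ge R_g(\zeta,\zeta')+\tfrac{t^3}{4}\big|[\mu(\zeta),\mu(\zeta')]\big|^2 .$$
\end{lemma}

\begin{proof}
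Scale the metric of $K$ by $1/t$. The action map $K\times(P,g)\to(P,g')$ is then a Riemannian submersion. It pulls $\zeta$ back to $(\mu(\zeta),\zeta)$ at the identity of $K$. Now apply O'Neill's formula.
\end{proof}

\section{The diagonal tori}\label{diag}

Let $T_1S^n$ be the set of orthonormal pairs $(x,w)$ in $\mb R^{n+1}$. The map
$$(x,w,r)\mapsto(x,y),\qquad y=\cos r\,x+\sin r\,w,$$
identifies $T_1S^n\times(0,\pi)$ with $E_0=\{(x,y)\in E: y\ne\pm x\}$. Each point of $E_0$ lies on exactly one diagonal torus. Thus $Z$ is a section of $\Gr(E)$ over $E_0$, and this part of $Z$ is dense in $Z$.

Let $X$ be the geodesic vector field of $T_1S^n$, let $Y=\partial_r$, and let $\alpha=\la w,dx\ra$ be the contact form. On $E_0$ we have
\begin{equation}\label{frames}
X=e_1+e_2,\qquad Y=e_2,\qquad e_1^\flat=\alpha,\qquad e_2^\flat=\alpha+dr .
\end{equation}

\begin{lemma}\label{tg}
Let $g$ be adapted. Then the diagonal tori are flat and totally geodesic, and $e_1,e_2$ are parallel along them. The function $\sec_g$ and its differential vanish on $Z$.
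\end{lemma}

\begin{proof}
Let $W$ be a constant linear combination of $X$ and $Y$. By \eqref{frames}, $\beta=g(W,\cdot)$ is a constant combination of $\alpha$ and $dr$. Hence $|W|$ is constant and $\iota_Wd\beta=0$. So
$$g(\nabla_WW,\cdot)=\iota_Wd\beta+\tfrac12d|W|^2=0 .$$
Since $[X,Y]=0$, the first assertion follows by polarization and continuity. In particular $\sec_g=0$ on $Z$. By the Codazzi equation, the derivative of $\sec_g$ along the fibres of $\Gr(E)\to E$ vanishes on $Z$. Over $E_0$, these fibres and $Z$ together span the tangent space of $\Gr(E)$. This proves the last assertion there, and hence everywhere.
\end{proof}

In particular, an adapted metric which is $C^4$-close to an admissible one is admissible.

We identify $\mf{so}(n+1)$ with $\Lambda^2\mb R^{n+1}$ by $(p\wedge q)z=\la p,z\ra q-\la q,z\ra p$, and use the standard inner product on $\Lambda^2$. We write covectors at $(x,y)\in E$ as pairs $(p,q)$ by means of the product metric. For the diagonal action of $\mathrm{SO}(n+1)$,
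$$\mu(p,q)=x\wedge p+y\wedge q .$$
Our background metric $g_0$ is defined by
$$g_0^\ast=|p|^2+|q|^2+2|\mu|^2 .$$
It is invariant under the diagonal action of $\mathrm O(n+1)$ and under the antipodal map of each factor. The vector dual to $e_i^\flat$ is $e_i+2(e_1+e_2)$, so $g_0$ is adapted.

Let $Z^\perp\subset\Gr(E)$ consist of the planes spanned by $(p,0)$ and $(0,q)$ at $(x,y)$, where $x,p,y,q$ are orthonormal. It is a compact submanifold disjoint from $Z$.

\begin{lemma}\label{background}
The function $\sec_{g_0}$ is nondegenerate along $Z$ and along $Z^\perp$, and positive elsewhere.
\end{lemma}

\begin{proof}
For $\zeta=(p,q)$ and $\zeta'=(p',q')$, Lemma \ref{cheeger} gives
\begin{equation}\label{lower}
R_{g_0}(\zeta,\zeta')\ge|p\wedge p'|^2+|q\wedge q'|^2+2\big|[\mu(\zeta),\mu(\zeta')]\big|^2 .
\end{equation}
The sum of the first two terms vanishes exactly on the mixed planes, which are spanned by unit covectors $(p,0)$ and $(0,q)$. It is nondegenerate along them.

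For a mixed plane put $u=x\wedge p$ and $v=y\wedge q$. Let $P_1,P_2\subset\mb R^{n+1}$ be the corresponding $2$-planes, with principal angles $\theta_1,\theta_2$. Choose orthonormal bases $x_1,x_2$ of $P_1$ and $y_i=\cos\theta_i\,x_i+\sin\theta_i\,n_i$ of $P_2$, with $n_i\perp P_1$. Then
$$\pm[u,v]=\cos\theta_1\sin\theta_2\,x_2\wedge n_2+\sin\theta_1\cos\theta_2\,x_1\wedge n_1 .$$
So $|[u,v]|$ vanishes only if $P_1=P_2$ or $P_1\perp P_2$, and it is bounded below by a multiple of the distance to this set. The map sending a mixed plane to $(P_1,P_2)$ is a submersion. Therefore the right side of \eqref{lower} is at least a multiple of the squared distance to the mixed planes with $P_1=P_2$ or $P_1\perp P_2$. Their $g_0$-duals are the planes in $Z$ and $Z^\perp$.

It remains to see that $\sec_{g_0}=0$ on $Z^\perp$. For $P_1\perp P_2$, let $\rho_i$ be $+1$ on $P_i$ and $-1$ on $P_i^\perp$. The torus $(S^n\cap P_1)\times(S^n\cap P_2)$ is the common fixed set of the isometries $(\rho_1,-\rho_1)$ and $(-\rho_2,\rho_2)$. It is also an orbit of a torus of isometries. Hence it is totally geodesic and flat.
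\end{proof}

\section{The orthogonal tori}\label{orth}

In this section $\mb F^m$ is $\mb C^4$, $\mb H^2$ or $\mb C^3$. We prove:

\begin{proposition}\label{start}
In these three cases, there is a metric on $E$ which satisfies the hypotheses of Theorem \ref{deform}.
\end{proposition}

We first recall some linear algebra; see \cite{HL}. A $4$-form $\Phi$ acts on $\Lambda^2$ by $\la\Phi(u),v\ra=\Phi(u\wedge v)$.

If $n=7$, let $K=\mathrm{Spin}(7)\subset\mathrm{SO}(8)$ and let $\Phi$ be the Cayley form. The subgroups $\mathrm{Spin}(2)$ and $\mathrm{Spin}(3)$ act on $S^7$ by the complex and quaternionic Hopf actions, so we may assume $G\subset K$. We choose the sign of $\Phi$ so that it acts by $-1$ on $\mf k$ and by $3$ on $\mf k^\perp$. Put $\omega=0$ and $c_n=\frac14$.

If $n=5$, let $K=\mathrm U(3)\supset G$, let $\omega$ be the K\"ahler form, and put $\Phi=\frac12\omega^2$ and $c_n=\frac12$.

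In both cases $K$ preserves $\Phi$, and we have the following facts, where $\mf p=\mf k^\perp$.
\begin{enumerate}
\item[(a)] $(\mf{so}(n+1),\mf k)$ is a symmetric pair of rank one. Indeed, it is the pair of $S^7$ (by triality) or of $\mb{CP}^3$.
\item[(b)] The projection to $\mf p$ is $u_{\mf p}=c_n\big(u+\Phi(u)-\omega(u)\omega\big)$.
\item[(c)] If $\Phi$ restricts to a unit volume form on a $4$-plane $V$, then the involution which is $+1$ on $V$ and $-1$ on $V^\perp$ preserves $\Phi$. Here $V$ is a Cayley plane or a complex plane, respectively.
\end{enumerate}

Let $C\subset Z^\perp$ be the compact set of planes for which $|\Phi(x,p,y,q)|=1$.

\begin{lemma}\label{calibrated}
Let $x,p,y,q$ be orthonormal, $u=x\wedge p$ and $v=y\wedge q$. If $\omega(u)=\omega(v)=0$ and $[u_{\mf k},v_{\mf k}]=0$, then $|\Phi(x,p,y,q)|=1$.
\end{lemma}

\begin{proof}
The $\mf k$-component of $[u,v]=0$ gives $[u_{\mf p},v_{\mf p}]=0$. By (a), $u_{\mf p}$ and $v_{\mf p}$ are linearly dependent. By (b), $|u_{\mf p}|^2=|v_{\mf p}|^2=c_n$ and $\la u_{\mf p},v_{\mf p}\ra=c_n\Phi(x,p,y,q)$.
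\end{proof}

Define a $K$-invariant symmetric tensor $h_\Phi$ on $E$ by its value on a tangent vector $(p,q)$ at $(x,y)$:
$$h_\Phi\big((p,q),(p,q)\big)=\la x,y\ra\,\Phi(x,p,y,q).$$
Put $g_s=g_0+sh_\Phi$. Along a diagonal torus we have $h_\Phi(e_i,\cdot)=0$, since three of the arguments of $\Phi$ lie in one $2$-plane. So $g_s$ is adapted.

\begin{lemma}\label{cayley}
The family $k_s=\sec_{g_s}$ satisfies $\dot k=0$ on $Z^\perp$, and its second variation is positive on $C$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{\la x,y\ra=0\}\subset E$. We have $g_s=g_0$ at the points of $\Sigma$. Fix $(x,y)\in\Sigma$. For unit vectors $p,q\perp x,y$, not necessarily orthogonal to each other, let $\sigma(p,q)$ be the plane spanned by $(p,0)$ and $(0,q)$. It is tangent to $\Sigma$, and these two vectors are $g_0$-orthogonal.

Step (1): We claim that there are constants $\lambda$ and $\lambda'\ne0$ with
\begin{equation}\label{gauss}
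k_s(\sigma(p,q))=\tfrac3{10}\la p,q\ra^2+\big(\lambda\la p,q\ra+s\lambda'\Phi(x,p,y,q)\big)^2 .
\end{equation}

The hypersurface $\Sigma$ is the Stiefel manifold $\mathrm{SO}(n+1)/\mathrm{SO}(n-1)$. The action fields of $x\wedge p$, $y\wedge q$ and $x\wedge y$ have the values $(p,0)$, $(0,q)$ and $(y,-x)$ at our point. Their squared $g_0$-lengths are $\frac13$, $\frac13$ and $\frac25$. Hence $3g_0|_\Sigma$ is the normal homogeneous metric, multiplied by $\frac65$ along the circle fibres over the oriented Grassmannian of $2$-planes. The bracket $[x\wedge p,y\wedge q]=\pm\la p,q\ra x\wedge y$ is vertical. By O'Neill's formula, the curvature of $\sigma(p,q)$ in $\Sigma$ is
$$3\big(1-\tfrac34\cdot\tfrac65\big)\la p,q\ra^2=\tfrac3{10}\la p,q\ra^2 .$$

Let $\mathrm{II}_s$ be the second fundamental form of $\Sigma$ for $g_s$. Let $\rho$ be the reflection in $y^\perp$. The $g_0$-isometry $(\rho,-\rho)$ fixes $(x,y)$, preserves the lines through $(p,0)$ and $(0,q)$, and reverses the normal of $\Sigma$. So $\mathrm{II}_0$ vanishes on both lines. By $\mathrm O(n-1)$-invariance, $\mathrm{II}_0((p,0),(0,q))$ is a multiple of $\la p,q\ra$. Finally, $\mathrm{II}_s-\mathrm{II}_0$ is $\pm\frac s2$ times the normal derivative of $h_\Phi$. This derivative is a nonzero constant multiple of the quadratic form $\Phi(x,p,y,q)$. The Gauss equation now gives \eqref{gauss}. In particular $\dot k=0$ on $Z^\perp$.

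Step (2): Let $z=\sigma(p,q)\in C$. We show that the minimum in \eqref{Qdef} is attained on planes of the form covered by Step (1). The function of $\zeta$ to be minimized is convex, so a minimizer may be averaged over any finite linear group which preserves it.

Let $V$ be the span of $x,p,y,q$. By (c), the involution associated with $V$ is an isometry of every $g_s$. Its fixed set $S^3\times S^3\subset V\times V$ is totally geodesic, and we may take $\zeta$ tangent to $\Gr(S^3\times S^3)$.

On $V$ the form $\Phi$ is a volume form. Thus the reflections $\rho_p,\rho_q$ of $V$ in $p^\perp$ and $q^\perp$ carry $g_s|_{S^3\times S^3}$ to $g_{-s}|_{S^3\times S^3}$. They fix $z$. So we may further assume
$$\rho_p\zeta=\rho_q\zeta=-\zeta .$$
No nonzero vector in $T_{(x,y)}(S^3\times S^3)$ is reversed by both reflections, so $\zeta$ does not move the base point. As an element of $\mathrm{Hom}(z,T_{(x,y)}/z)$, it sends $(p,0)$ to a multiple of $(q,0)$, and $(0,q)$ to a multiple of $(0,p)$. Hence $\zeta$ is the velocity of a curve $\sigma(p_s,q_s)$.

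Let $\theta$ be the derivative of $\la p_s,q_s\ra$ at $s=0$. By \eqref{gauss},
$$Q(z)=\tfrac3{10}\theta^2+(\lambda\theta\pm\lambda')^2>0. $$
This finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
For small $s$ and $\varepsilon>0$, define a $K$-invariant metric $g$ by
$$g^\ast=g_s^\ast+\varepsilon\big(|\mu_{\mf k}|^2-c_n\omega(\mu)^2\big)
=g_s^\ast+\varepsilon\big((1-c_n)|\mu|^2-c_n\Phi(\mu\wedge\mu)\big).$$
The second equality is (b). On a diagonal torus, $u=\mu(e_1^\flat)=\mu(e_2^\flat)$ is the unit $2$-vector of the plane of the great circle. Its action field is $e_1+e_2$, and $\Phi(u)$ annihilates $x$ and $y$. Hence $g$ is adapted.

We regard planes as planes of covectors. Then $Z$ is the same set for all adapted metrics. The set $\mc H$ of horizontal planes is also independent of the metric: it consists of the planes which annihilate the $G$-orbits.

By Lemmas \ref{tg} and \ref{background}, we can fix $\varepsilon>0$ and an open neighbourhood $\mc U$ of $Z$ such that, for all small $s$, the metric $g$ is admissible and has positive curvature on $\mc U\setminus Z$. By O'Neill's formula, the quotient has positive curvature on $(\mc H\cap\mc U)\setminus Z$.

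We have $\omega(\mu)=0$ on horizontal covectors. So $g$ induces the same metric on $M$ as the Cheeger deformation $g_s^\ast+\varepsilon|\mu_{\mf k}|^2$. By Lemma \ref{cheeger} and O'Neill's formula, the unnormalized curvature of $M$ is at least
\begin{equation}\label{quot}
R_{g_s}(\zeta,\zeta')+\tfrac{\varepsilon^3}4\big|[\mu_{\mf k}(\zeta),\mu_{\mf k}(\zeta')]\big|^2 .
\end{equation}
For $s=0$, Lemmas \ref{background} and \ref{calibrated} show that \eqref{quot} is nonnegative on the compact set $\mc H\setminus\mc U$, and vanishes there only on $C$. For small $s\ne0$, its first term is positive on a fixed neighbourhood of $C$, by Lemmas \ref{cayley} and \ref{secondorder}. On the rest of $\mc H\setminus\mc U$, the sum stays positive by continuity.
\end{proof}

\section{Geodesic flows on the base}\label{flow}

We return to general $m$. Let $D=\mathrm{diag}(1,2,\dots,m)$, and put
$$\mc N=\{(x,w)\in T_1S^n:\ w\perp x\mb F\},\qquad \tau(x,w)=\mathrm{Im}(x^\ast Dw)\in\mathrm{Im}\,\mb F .$$
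Thus $\mc N/G$ is the unit tangent bundle of $B$.

Let $\phi$ be a smooth function on $B$, regarded as a $G$-invariant function on $S^n$. Consider the round metric multiplied by $e^{2\delta\phi}$. We identify its unit tangent bundle with $T_1S^n$ by rescaling, and write $X_\delta$ for its geodesic vector field. This field is $G$-invariant and tangent to $\mc N$. The aim of this section is:

\begin{proposition}\label{spread}
There are a function $\phi$ and a constant $m_0>0$ with the following property. For every small $\delta>0$ there is a smooth $G$-invariant function $f_\delta$ on $T_1S^n$ such that
$$|\tau|^2+X_\delta X_\delta f_\delta\ge m_0\quad\text{on }\mc N .$$
\end{proposition}

Let $\mc O$ be the manifold of oriented closed geodesics of $B$. It is compact and symplectic, and $T_\gamma\mc O$ is the space of normal Jacobi fields along $\gamma$. Let $\bar\phi(\gamma)$ be the mean of $\phi$ over $\gamma$, and let $V_\phi$ be the Hamiltonian vector field of $\bar\phi$. The derivative of $x^\ast Dw$ along $X_0$ is real, so $|\tau|$ descends to a function on $\mc O$.

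\begin{lemma}\label{generic}
There is a smooth function $\phi$ such that $|\tau|$ does not vanish identically on any orbit of $V_\phi$.
\end{lemma}

\begin{proof}
Let $A$ be the Killing field of $B$ induced by $x\mapsto iDx$. Put
$$\kappa(\gamma)=\la A,\gamma'\ra=\la iDx,w\ra .$$
We have $\kappa=0$ wherever $\tau=0$. For $\mb F=\mb C$ this holds because $|\kappa|=|\tau|$. For $\mb F=\mb H$, the equations $x^\ast w=0$ and $\tau=0$ force $\bar x_1w_1$ and $\bar x_2w_2$ to be real. Then $x_j$ and $w_j$ are dependent over $\mb R$, and $\la ix_j,w_j\ra=0$.

The Hamiltonian field $V_\kappa$ of $\kappa$ is, up to a constant factor, the normal part of $A$ along $\gamma$. Since $A$ has finitely many zeros, $V_\kappa\ne0$ on $\mc O_0=\{\kappa=0\}$. So $\mc O_0$ is a compact hypersurface. It suffices to find $\phi$ such that no orbit of $V_\phi$ lies in $\mc O_0$.

We use the following observation. Given nonzero $a,b\in T_\gamma\mc O$ and $j\ge1$, there is a smooth function $\psi$ on $B$ such that
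\begin{equation}\label{jet}
d^i\bar\psi(\gamma)=0\quad(0\le i<j),\qquad d^j\bar\psi(\gamma)(a,b,\dots,b)\neq0 .
\end{equation}
Indeed, choose a point of $\gamma$ at which both Jacobi fields are nonzero. Choose a function $f$ which vanishes on $\gamma$ and has $df(a)\ne0$ and $df(b)\neq0$ at that point. Let $\psi=\chi f^j$, where $\chi\ge0$ is a bump function at the point with small support. The last expression in \eqref{jet} is then $j!$ times the mean of $\chi\,df(a)\,df(b)^{j-1}$ over $\gamma$.

Let $d=\dim\mc O$. For $\phi\in C^l(B)$ with $l$ large, $\gamma\in\mc O_0$ and $1\le j\le d$, put
$$\Gamma_j(\phi,\gamma)=(V_\phi^j\kappa)(\gamma)=-\big(V_\phi^{j-1}V_\kappa\bar\phi\big)(\gamma).$$
By \eqref{jet} with $j=1$, the linear map $\phi\mapsto V_\phi(\gamma)$ is onto $T_\gamma\mc O$.

Suppose that $V_\phi(\gamma)\ne0$, and take $\psi$ as in \eqref{jet} for $a=V_\kappa(\gamma)$ and $b=V_\phi(\gamma)$. Varying $\phi$ in the direction $\psi$ does not change $\Gamma_i$ for $i<j$. It changes $\Gamma_j$ at the rate $-d^j\bar\psi(a,b,\dots,b)\ne0$. So $(\Gamma_1,\dots,\Gamma_d)$ is a submersion at $(\phi,\gamma)$.

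Since $\dim\mc O_0=d-1$, the parametric transversality theorem gives a function $\phi$ for which neither $V_\phi$ nor $(\Gamma_1,\dots,\Gamma_d)$ has a zero on $\mc O_0$. This is an open condition, so $\phi$ may be taken smooth. No orbit of $V_\phi$ then lies in $\mc O_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spread}]
Take $\phi$ from Lemma \ref{generic}. By compactness there are $T_0,m_0>0$ such that the mean of $|\tau|^2$ over the time interval $[-T_0,T_0]$ is at least $2m_0$ on every orbit of $V_\phi$.

The geodesic flow of $B$ is periodic, so the averaging theorem for one frequency applies \cite[\S52]{Ar}. It says that, for $|t|\le T_0/\delta$, the projection to $\mc O$ of an orbit of $X_\delta$ stays within $O(\delta)$ of an orbit of the averaged field. With a suitable normalization of the symplectic form, the averaged field is $\delta V_\phi$. Indeed, the momentum of any Killing field $A'$ of $B$ changes at the rate $\delta A'\phi$, whose mean is $\delta A'\bar\phi$, and these momenta embed $\mc O$.

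Let $\varphi_t$ be the flow of $X_\delta$ and $T=T_0/\delta$. For small $\delta$ we obtain
$$\frac1{2T}\int_{-T}^T|\tau|^2\circ\varphi_t\,dt\ge m_0\quad\text{on }\mc N .$$
Define
$$f_\delta=\frac1{4T}\int_{-T}^T(T-|t|)^2\,|\tau|^2\circ\varphi_t\,dt .$$
Two integrations by parts show that $|\tau|^2+X_\delta X_\delta f_\delta$ equals the mean above.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{deform}}\label{proofs}

Let $g$ be as in Theorem \ref{deform}, and let $\phi$ be as in Proposition \ref{spread}. We first deform $g$ so that its flats follow the flow of $X_\delta$.

Splitting $y$ into its components along $x$ and orthogonal to $x$, we regard $E$ as the unit sphere bundle of $\mb R\oplus TS^n$ over the first factor. Conjugate the Levi-Civita connection of the conformal metric of Section \ref{flow} by the rescaling $e^{\delta\phi}$. This gives a connection $\nabla^\delta$ on $TS^n$ which preserves the round metric, and hence a connection on the bundle $E\to S^n$.

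Let $I_\delta$ be the automorphism of $TE$ which is the identity on the fibres of $E\to S^n$, and which sends the $\nabla^\delta$-lift of a vector $p$ to the $\nabla^0$-lift of $e^{\delta\phi}p$. Put
$$g^\delta=g(I_\delta\,\cdot,I_\delta\,\cdot),\qquad Z_\delta=I_\delta^{-1}Z .$$
The metric $g^\delta$ is smooth and $G$-invariant. It depends smoothly on $\delta$, and $g^0=g$. On $E_0$, the field $X_\delta$ is the $\nabla^\delta$-lift of $e^{-\delta\phi}w$. Therefore
$$I_\delta X_\delta=X,\qquad I_\delta Y=Y,\qquad \alpha\circ I_\delta=e^{\delta\phi}\alpha,\qquad dr\circ I_\delta=dr .$$

The form $e^{\delta\phi}\alpha$ is the contact form whose Reeb field is $X_\delta$. So the proof of Lemma \ref{tg} applies to $g^\delta$. It shows that the leaves spanned by $X_\delta$ and $Y$ are flat and totally geodesic, and that $\sec_{g^\delta}$ and its differential vanish on $Z_\delta$. On each leaf we use coordinates $(t,r)$ with $\partial_t=X_\delta$. In these coordinates, $g^\delta$ has constant coefficients which do not depend on $\delta$. Since $g$ is admissible, $\sec_{g^\delta}$ is nondegenerate along $Z_\delta$ for small $\delta$, uniformly in $\delta$.

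For $\xi\in\mathrm{Im}\,\mb F$, the action field $\xi^\ast=(x\xi,y\xi)$ satisfies
\begin{equation}\label{action}
dr(\xi^\ast)=0,\qquad\alpha(\xi^\ast)=\la x\xi,w\ra .
\end{equation}
So a plane in $Z_\delta$ is horizontal for $E\to M$ exactly when $(x,w)\in\mc N$. The images of these planes form a compact submanifold $\bar Z_\delta\subset\Gr(M)$, which depends smoothly on $\delta$.

\begin{lemma}\label{quotient}
For small $\delta$, the curvature of the quotient of $g^\delta$ is nondegenerate along $\bar Z_\delta$ and positive elsewhere.
\end{lemma}

\begin{proof}
The leaves in $\mc N\times(0,\pi)$ are horizontal. They project to flat totally geodesic surfaces, so the curvature vanishes on $\bar Z_\delta$.

The functions $\la x\xi,w\ra$ cut out $\mc N$ transversally. By \eqref{action}, a horizontal plane at distance $\rho$ from $Z_\delta$ is therefore at distance $O(\rho)$ from the horizontal part of $Z_\delta$. By O'Neill's formula, the curvature of the quotient is at least $c\,\dist(\cdot,\bar Z_\delta)^2$ on a neighbourhood of $\bar Z_0$ which does not depend on $\delta$. Outside this neighbourhood it is positive for $\delta=0$ by hypothesis, and hence for small $\delta$.
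\end{proof}

Now define a $G$-invariant tensor $h_D$ on $E$ by
$$h_D\big((p,q),(p,q)\big)=\la Dp,p\ra-\la Dx,x\ra|p|^2 .$$
It is pulled back from the first factor. There it is half the Lie derivative of the round metric along the projective vector field $Dx-\la Dx,x\ra x$.

Let $k^\delta_s$ be the sectional curvature of the quotient of $g^\delta+sh_D$. The first variation of this quotient metric is the restriction of $h_D$ to horizontal vectors. We have $h_D(Y,\cdot)=0$, and $h_D(X_\delta,X_\delta)$ does not depend on $r$. Hence $L(h_D)=0$ on every leaf. By Lemma \ref{firstorder} and continuity, $\dot k^\delta=0$ on $\bar Z_\delta$. Let $Q_\delta$ be the second variation of $k_s^\delta$.

\begin{lemma}\label{tilt}
There is a constant $c_0>0$ such that $Q_0\ge c_0|\tau|^2$ on $\bar Z_0$.
\end{lemma}

\begin{proof}
Step (1): We show that the diagonal tori have second fundamental form $O(s^2)$ for $g+sh_D$.

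Let $W$ be a constant combination of $e_1,e_2$, and let $\nu$ be $g$-normal to the torus. Since $g$ is adapted, $\nu$ is also normal for the product metric. Extend $W$ and $\nu$ to commuting fields. By the Koszul formula and $\nabla_WW=0$, the first variation of $\mathrm{II}(W,W)$ has $\nu$-component
$$W\big(h_D(W,\nu)\big)-\tfrac12\,\nu\big(h_D(W,W)\big).$$
This expression does not involve $g$. We may therefore compute it with the product connection, for which also $\nabla_WW=0$. On the round sphere,
$$(\nabla_zh_D)(p,p')=-\la z,p\ra\la Dx,p'\ra-\la z,p'\ra\la Dx,p\ra-2\la Dx,z\ra\la p,p'\ra .$$
Let $\nu_1\perp w$ be the first component of $\nu$. Our expression is a multiple of
$$(\nabla_wh_D)(w,\nu_1)-\tfrac12(\nabla_{\nu_1}h_D)(w,w)=-\la Dx,\nu_1\ra+\la Dx,\nu_1\ra=0 .$$

Step (2): Let $\hat k_s=\sec_{g+sh_D}$ on $\Gr(E)$. The metric induced on a diagonal torus has the form
$$(a_1+sf(t))\,dt^2+a_2(dr+a_3\,dt)^2$$
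with constants $a_i$, so it is flat. By Step (1) and the Gauss equation, $\hat k_s=O(s^4)$ on $Z$. By the Codazzi equation, the derivative of $\hat k_s$ along the fibres of $\Gr(E)\to E$ is $O(s^2)$ on $Z$. As in Lemma \ref{tg}, it follows that $d\hat k_s=O(s^2)$ on $Z$.

Thus, for a curve $\sigma_s$ in $\Gr(E)$ with $\sigma_0\in Z$,
\begin{equation}\label{hess}
\hat k_s(\sigma_s)=\tfrac{s^2}2\mathrm{Hess}\,\hat k_0(\dot\sigma,\dot\sigma)+O(s^3)\ge cs^2|\dot\sigma^\perp|^2+O(s^3).
\end{equation}
Here $\dot\sigma^\perp$ is the component normal to $Z$, and $c>0$ since $g$ is admissible.

Step (3): A curve in $\Gr(M)$ starting in $\bar Z_0$ lifts to a curve $\sigma_s$ of planes which are horizontal for $g+sh_D$. Near $\sigma_0$, choose vectors $W(\sigma)\in\sigma$ which depend smoothly on $\sigma\in\Gr(E)$ and equal $e_1-e_2$ on $Z$. Put $F_\xi(\sigma)=g(\xi^\ast,W(\sigma))$.

The form $g(e_1-e_2,\cdot)$ is a multiple of $dr$. So by \eqref{action}, $F_\xi$ vanishes on all of $Z$ near $\sigma_0$, including the planes which are not horizontal. Differentiating $(g+sh_D)(\xi^\ast,W(\sigma_s))=0$ gives
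$$dF_\xi(\dot\sigma^\perp)=-h_D(\xi^\ast,e_1-e_2)=-\la Dx\xi,w\ra=-\la\xi,\tau\ra .$$
Hence $|\dot\sigma^\perp|\ge c'|\tau|$, where $c'>0$ is uniform by compactness. By O'Neill's formula, the curvature of the image of $\sigma_s$ in $M$ is at least $\hat k_s(\sigma_s)$. The lemma now follows from \eqref{hess}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
The submanifold $\bar Z_\delta$ and the family $k^\delta_s$ depend smoothly on $\delta$. By Lemmas \ref{secondorder} and \ref{tilt},
$$Q_\delta\ge c_0|\tau|^2-o(1)\qquad(\delta\to0),$$
uniformly on $\bar Z_\delta$.

Fix a smooth function $\chi:[0,\pi]\to[0,1]$ which vanishes near the endpoints and equals $1$ on $[\frac\pi4,\frac{3\pi}4]$. Then $\chi(r)+\frac12\cos2r$ has a positive minimum. With $f_\delta$ and $m_0$ from Proposition \ref{spread}, put
$$h'=c_0\Delta\Big(-2\chi(r)f_\delta\,dr^2+\frac{m_0\cos 2r}{4\,g(X,X)}\,g^\delta\Big).$$
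Here $\Delta$ and $g(X,X)$ are positive constants, and $\cos2r=2\la x,y\ra^2-1$. So $h'$ is a smooth $G$-invariant tensor on $E$. By \eqref{Ldef}, on every leaf
$$L(h')=c_0\chi(r)X_\delta X_\delta f_\delta+\tfrac12c_0m_0\cos2r .$$

Consider the metrics $g^\delta+sh_D+s^2h'$. The last term changes the quotient metric by $s^2h'+O(s^3)$ on horizontal vectors. By Lemma \ref{firstorder}, the second variation of the curvature of the quotient becomes $Q_\delta+L(h')$ over $E_0$. By Proposition \ref{spread},
\begin{align*}
Q_\delta+L(h')&\ge c_0\chi(r)\big(|\tau|^2+X_\delta X_\delta f_\delta\big)+\tfrac12c_0m_0\cos2r-o(1)\\
&\ge c_0m_0\big(\chi(r)+\tfrac12\cos2r\big)-o(1).
\end{align*}
The error term does not involve $f_\delta$. By continuity, the same bound holds on all of $\bar Z_\delta$.

Fix $\delta>0$ so small that this bound is positive. By Lemma \ref{secondorder}, the quotient of $g^\delta+sh_D+s^2h'$ has positive curvature on a fixed neighbourhood of $\bar Z_\delta$ for all small $s\ne0$. On the complement of this neighbourhood, the curvature is positive for small $s$ by Lemma \ref{quotient} and compactness. Since $\delta$, and then $s$, can be taken arbitrarily small, the theorem follows.
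\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three manifolds are the quotients $M=E/G$ for $\mb F^m=\mb C^4$, $\mb H^2$ and $\mb C^3$. They are simply connected because $E$ is simply connected and $G$ is connected. Apply Theorem \ref{deform} to the metric given by Proposition \ref{start}.
\end{proof}

\end{document}
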